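\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\bRic}{\overline{\operatorname{Ric}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Ancient flows asymptotic to the Bryant soliton times $\R^l$]{Ancient Ricci flows asymptotic to the Bryant soliton times a Euclidean factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 53E20; Secondary: 53C24, 53C25}
\keywords{Ancient Ricci flow, steady gradient Ricci soliton, Bryant soliton, harmonic map heat flow}

\begin{abstract}
Let $(M^n,g(t))$ be a complete ancient Ricci flow, with bounded curvature on compact time intervals, whose blow-down is the cylinder $\R^k\times S^{n-k}$ and whose linear mode is dominant in the sense of Bamler and Lai. We prove that if $n-k\ge20$, then the flow is the product of the Bryant soliton with $\R^{k-1}$, up to scaling. The number $k$ is arbitrary, and nothing is assumed about the sign of the curvature or the topology of $M$. As an application, a steady gradient Ricci soliton with bounded curvature and such a blow-down either is this product or has dominant quadratic mode. The proof rests on a monotonicity formula for distance nonincreasing maps between Ricci flows.
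\end{abstract}

\maket\-itle

\section{Introduction}

Let $(M^n,g(t))$, $t\in I=(-\infty,T)$, be an ancient Ricci flow. We always assume that $M$ is connected, that the time slices are complete, and that the curvature is bounded on compact time intervals. Following Bamler--Lai \cite{BL}, we call the flow \emph{asymptotically $(n,k)$-cylindrical}, $1\le k\le n-2$, if for some $p\in M$ the pointed manifolds $(M,|t|^{-1}g(t),p)$ converge smoothly to a round cylinder $\R^k\times S^{n-k}$ as $t\to-\infty$. By \cite[Theorem 1.1]{BL}, if such a flow is not the shrinking cylinder, then the leading deviation of the spherical factor is either linear in the axial variables, of size $|t|^{-1/2}$, or quadratic, of size $1/\log|t|$. One says that the \emph{linear mode}, respectively the \emph{quadratic mode}, is \emph{dominant}.

The model for the linear case is the Bryant steady soliton times $\R^{k-1}$. We show that there is no other example once the spherical factor has dimension at least $20$.

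\begin{theo}\label{main}
Let $(M^n,g(t))$ be an asymptotically $(n,k)$-cylindrical ancient Ricci flow with dominant linear mode, and suppose that $n-k\ge20$. Then, up to scaling, it is isometric to the product of the $(n-k+1)$-dimensional Bryant soliton with $\R^{k-1}$.
\end{theo}

For $k=1$, the Bryant soliton has been characterized under curvature positivity by Brendle \cite{Bre}, Brendle--Naff \cite{BN}, Deng--Zhu \cite{DZ} and Zhao--Zhu \cite{ZZ}. Chan--Lai \cite{CL} removed the curvature assumption for steady gradient solitons with $k=1$, in all dimensions, using the positive mass theorem. For general $k$, Bamler--Lai obtained the conclusion of Theorem \ref{main} in all dimensions for $\kappa$-solutions, which have nonnegative curvature operator \cite[Theorem 1.4]{BL}. Without that assumption they proved that the flow is exponentially asymptotic to the model. They name the lack of a comparison principle as the obstacle to a classification like the one known for mean curvature flow \cite{BL-MCF}. To our knowledge, Theorem \ref{main} is the first such classification for $k\ge2$ without a curvature sign condition, even among steady solitons.

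Theorem \ref{main} will be deduced from a rigidity statement whose proof is independent of \cite{BL}. Let $B^{m+1}$ be the Bryant soliton and $(N,\bar g)=B\times\R^l$. We normalize the potential $\bar f$ of $B$ by
\[
\bRic=\bar\nabla^2\bar f,\qquad \bar R+|\bar\nabla\bar f|^2=1,\qquad \min\bar f=0,
\]
and put $X=\bar\nabla\bar f$. We say that $(M,g(t))$ is \emph{exponentially asymptotic to $N$} if there is a smooth family of open embeddings $\Xi_t:\{\bar f>L_0\}\to M$, $t\in I$, such that
\begin{equation}\label{asym}
\partial_t\Xi_t=d\Xi_t(X),\qquad
|\bar\nabla^i(\Xi_t^*g(t)-\bar g)|\le C_ie^{-c_i\bar f}\quad(i\ge0),
\end{equation}
with constants $C_i,c_i>0$ independent of $t$.

\begin{theo}\label{rigid}
Let $m\ge20$ and $l\ge0$. An ancient Ricci flow which is exponentially asymptotic to $B^{m+1}\times\R^l$ is isometric to the Ricci flow induced by this soliton.
\end{theo}

Condition \eqref{asym} says nothing about the complement of the image of $\Xi_t$. For $l\ge1$ this set is noncompact, and its curvature need not stay bounded as $t\to-\infty$.

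For steady solitons we obtain the following.

\begin{cor}\label{steady}
Let $(M^n,g)$ be a complete steady gradient Ricci soliton with bounded curvature whose induced Ricci flow is asymptotically $(n,k)$-cylindrical, $n-k\ge20$. Then either $(M,g)$ is homothetic to $B^{n-k+1}\times\R^{k-1}$, or the quadratic mode is dominant. The second case occurs whenever $k\ge2$ and either $\Ric>0$ at some point or $R\to0$ at infinity.
\end{cor}

The proof has two parts. First we construct a harmonic map heat flow $\varphi$ from $M$ to $N$ which is $1$-Lipschitz and satisfies a Harnack inequality. That the Lipschitz bound is preserved between Ricci flows when the target is nonnegatively curved is an idea of Lee--Tam \cite{LT}. The Harnack inequality is a nonlinear relative of the one of Chow--Hamilton \cite{CH}. It bounds the scalar curvature of $M$ from below, and takes the place of the pointwise scalar curvature comparison in \cite{CL}. Then we show that a weighted and corrected excess of the volume of $M$ over that of $N$ decays exponentially in time, see \eqref{mono}. This excess is nonnegative and bounded as $t\to-\infty$, so it vanishes.

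The bound $20$ is not optimized, but some lower bound is needed for this method. For $m\le3$, Lemma \ref{algebra} fails to first order for every choice of the exponent $\delta\ge0$. Thus we do not settle the case of $\R^2\times S^2$, and we do not classify flows with dominant quadratic mode. The map $\varphi$ is constructed in Section 2, and the results above are proved in Section 3.

\section{Preliminaries}

In this section $(M,g(t))$ is as in Theorem \ref{rigid}, so $n=m+1+l$. Recall that $R\ge0$ \cite{Chen}. We write $\Box=\partial_t-\Delta$. Differential inequalities for nonsmooth functions are meant in the barrier sense. By the curvature bound, the maximum principle applies to subsolutions which are bounded above on compact time intervals. Unless indicated, positive constants $c,C$ may depend on the flow, but not on $t$ or on the parameters $\eps,\tau$ below.

\subsection{A barrier on the Bryant soliton}

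Write the metric of $B$ as $dr^2+w(r)^2g_{S^m}$. Its sectional curvatures $K_1=-w''/w$ and $K_2=(1-w'^2)/w^2$ are positive \cite{Bry}. The eigenvalues of its Ricci tensor are $mK_1$ and $\rho=K_1+(m-1)K_2$. The soliton equation and the Bianchi identity give $(w^{m+1}(K_2-K_1))'=K_1\bar f'w^{m+1}$. Hence
\begin{equation}\label{pinch}
0<K_1\le K_2,\qquad \bRic\le\rho\le\bar R/m\le 1/20 .
\end{equation}
At infinity, $\bar f/r\to1$, the curvature and its derivatives tend to zero, and the injectivity radius tends to infinity. Moreover $w'^2=cw^{-2}+O(w^{-4})$, and this expansion may be differentiated \cite{Bry,ACK}. Since $d\log w/d\bar f=\rho/(1-\bar R)$, it follows that $w^2=2(m-1)\bar f+O(\log\bar f)$ and
\begin{equation}\label{decay}
K_1\ge c(1+\bar f)^{-2},\qquad 2\rho=\bar f^{-1}+O(\bar f^{-2}\log\bar f).
\end{equation}
We regard $\rho$ as a function of the value $u$ of $\bar f$.

\begin{lem}\label{beta}
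There is a smooth function $\beta$ on $[0,\infty)$, comparable to $(1+u)^{-1}$, such that $\beta'<0$, $0<2\beta''\le|\beta'|\le C(1+u)^{-2}$ and
\begin{equation}\label{beta-ineq}
(1-3\rho)|\beta'|-\beta''-2\rho\beta\ge c(1+u)^{-5/2}.
\end{equation}
\end{lem}

\begin{proof}
Take $\beta=(1+u)^{-1}+(1+u)^{-3/2}+Ae^{-u/4}$. By \eqref{decay}, the first two terms contribute $(\frac12+o(1))u^{-5/2}$ to the left side of \eqref{beta-ineq}, and they satisfy $2\beta''\le|\beta'|$ for large $u$. By \eqref{pinch}, the last term contributes at least $\frac A{20}e^{-u/4}$. It contributes $\frac A8e^{-u/4}$ to $|\beta'|-2\beta''$. Choose $A$ large.
\end{proof}

\subsection{A lower bound of the scalar curvature}

After increasing $L_0$ we may assume $\frac12\bar g\le\Xi_t^*g(t)\le2\bar g$. On the image of $\Xi_t$ put
\[
\pi=(\pi_B,\pi_E)=\Xi_t^{-1},\qquad q=\bar f\circ\pi,\qquad z=q-2\langle\pi_E\rangle,
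\]
where $\langle y\rangle=(|y|^2+(100n)^2)^{1/2}$. Put $q=L_0$ elsewhere. We have $\partial_t\pi=-X\circ\pi$. If $q(x,t)\ge L>L_0$, then the image of $\Xi$ contains a spacetime neighborhood of $(x,t)$ of definite size. So $q$ is continuous on $M\times I$.

By \eqref{asym}, $\Box q=-1+O(e^{-cq})$ and $\Box\pi_E=O(e^{-cq})$. Fix $0<\alpha\le\min\{c_0,\dots,c_4,1/20\}$. For some $L_1>L_0$ we have on $\{q\ge L_1\}$ that $R\ge\frac12\bar R\circ\pi$, $\Box q\le-9/10$, $|\nabla q|^2\le2$, $\Box z\le-9/10$ and $|\nabla z|^2\le6$. Therefore
\begin{equation}\label{exp}
\Box e^{-\alpha q}\ge\tfrac\alpha2e^{-\alpha q},\qquad
\Box e^{-\alpha z}\ge\tfrac\alpha2e^{-\alpha z}\qquad\text{on }\{q\ge L_1\}.
\end{equation}
We fix a smooth function $\tilde q$ of $q$ which is a positive constant on $\{q\le L_1\}$, is nondecreasing in $q$, and equals $q$ on $\{q\ge L_1+1\}$.

For $L>L_1$, the function $w_L=\min\{1,e^{-\alpha(z-L)}\}$, extended by $1$ to all of $M\times I$, satisfies $\Box w_L\ge0$. Let $v_{L,\tau}$ be the bounded solution of the heat equation which equals $w_L$ at time $-\tau$.

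\begin{lem}\label{scalar}
Let $L>L_1$.
\begin{enumerate}
\item $v_{L,\tau}\to0$ pointwise as $\tau\to\infty$.
\item $R\ge c(L)>0$ on $\{q\le L\}$.
\item $M$ is orientable.
\item There is a smooth function $\theta$, comparable to $e^{-\alpha q}$, with $\Box\theta\ge c\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $0\le v\le w_L$ for $v=v_{L,\tau}$. Since $\Box(2(t+\tau)|\nabla v|^2+v^2)\le0$, also $|\nabla v|^2\le1/(2(t+\tau))$. As $M$ is connected and $\inf w_L(\cdot,t)=0$, the claim follows.

(2) Choose $c(L)$ so that $R\ge2c(L)$ on $\{q=L\}$. The function equal to $(1-R/c(L))_+$ on $\{q\le L\}$ and to $0$ elsewhere is a subsolution bounded by $w_L$. Hence it is bounded by every $v_{L,\tau}$, and it vanishes by (1).

(3) Otherwise the orientation cover is connected. Since $\{\bar f>L_0\}$ is simply connected, $\Xi$ has two disjoint lifts. Apply (2) to the cover with the first lift. Then $R\ge c$ on the image of the second lift, contrary to \eqref{asym}.

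(4) Let $\chi_1$ be smooth and nondecreasing, zero exactly on $(-\infty,L]$ and one on $[L+1,\infty)$. Put $\gamma(x)=\int_x^\infty\chi_1(s)e^{-\alpha s}ds$. Then $\gamma''\le\alpha|\gamma'|$, so $\Box\gamma(q)\ge|\gamma'(q)|/2$. Let $\chi_2$ be a cutoff equal to $1$ on $(-\infty,L+1]$ and to $0$ on $[L+2,\infty)$. By (2), $\chi_2(q)/R$ is bounded. We have $\Box R^{-1}\le-2|\Ric|^2/R^2\le-2/n$, and $\Box(\chi_2(q)/R)$ is bounded on $\{L+1\le q\le L+2\}$. So $\theta=\gamma(q)-c\chi_2(q)/R$ works for small $c$.
\end{proof}

\subsection{A comparison map and its Harnack inequality}

Consider a map $\varphi=(\psi,y)$ from $M$ to $B\times\R^l$ and a function $f$ on $M$, evolving by
\begin{equation}\label{flow}
\partial_t\varphi=\tr\nabla d\varphi-X\circ\varphi,\qquad \Box f=-1 .
\end{equation}
Up to the flow of $X$, the first equation is the harmonic map heat flow into the Ricci flow induced by $N$. Quantities on $N$ will be evaluated at $\varphi$. Define symmetric endomorphisms of $\varphi^*TN$ by
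\[
P=d\varphi\,d\varphi^*,\qquad D=1-P,\qquad Sv=\sum_{a,b}D_{ab}\,\overline{\rm Rm}(v,e_a)e_b,
\]
where $\{e_a\}$ is orthonormal and the sign is such that $S=\bRic$ if $D=1$. Thus $D\ge0$ means that $\varphi$ is $1$-Lipschitz. Let $P_B,D_B$ be the blocks of $P,D$ on $TB$. Note that $S$ depends only on $D_B$ and vanishes on $T\R^l$. Put
\begin{gather*}
u=\bar f\circ\varphi,\qquad \eta=\tr D_B=m+1-|d\psi|^2,\\
\xi=\partial_t\varphi+d\varphi(\nabla f),\qquad Z=R-2\Delta f-|\nabla f|^2+1 .
\end{gather*}
For a function $F$ on $N$ we have
\begin{equation}\label{chain}
\Box(F\circ\varphi)=-\bar\Delta F-XF+\langle D,\bar\nabla^2F\rangle .
\end{equation}
In particular $\Box u=-1+\tr S$.

Let $\Box$ act on sections of $\varphi^*TN$ through the pullback connection over spacetime. Differentiating \eqref{flow} and using $\bar\nabla X=\bRic$, we get
\[
\Box\,d\varphi=-d\varphi\circ\Ric-S\,d\varphi,\qquad
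\Box\,\partial_t\varphi=2\langle\Ric,\nabla d\varphi\rangle-S\,\partial_t\varphi .
\]
Also $\Box\,df=-df\circ\Ric$ and $\Box\Delta f=2\langle\Ric,\nabla^2f\rangle$. Hence
\begin{equation}\label{evol}
\begin{split}
\Box D&=2\textstyle\sum_{i,j}\nabla_i\nabla_j\varphi\otimes\nabla_i\nabla_j\varphi+SP+PS,\\
\Box\xi&=2\langle\Ric-\nabla^2f,\nabla d\varphi\rangle-S\xi,\\
\Box Z&=2|\Ric-\nabla^2f|^2 .
\end{split}
\end{equation}
The last formula is the known evolution of Perelman's weighted scalar curvature along the heat equation, cf.\ \cite{Str}.

Define a quadratic form on $\R\oplus\varphi^*TN$ by
\[
\mathcal H(a,p)=a^2Z-2a\langle p,\xi\rangle+\langle Dp,p\rangle,
\]
and let $\nu\ge0$ be the negative part of its least eigenvalue. By \eqref{evol},
\[
(\Box\mathcal H)(a,p)=2|a(\Ric-\nabla^2f)-\langle p,\nabla d\varphi\rangle|^2+2\langle Sp,Pp+a\xi\rangle .
\]
A unit eigenvector $(a,p)$ with eigenvalue $-\nu<0$ satisfies $Dp-a\xi=-\nu p$, that is, $Pp+a\xi=(1+\nu)p$. Thus
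\begin{equation}\label{nu}
\Box\nu\le-2(1+\nu)\langle Sp,p\rangle\qquad\text{where }\nu>0 .
\end{equation}

\begin{prop}\label{map}
There is a smooth solution $(\varphi,f)$ of \eqref{flow} on $M\times I$ with $|\nabla f|\le C$ and the following properties.
\begin{enumerate}
\item $\mathcal H\ge0$. In particular $0\le D\le1$.
\item For some $L_*>L_1$ and $\alpha_*>0$, on $\{q\ge L_*\}$ the pair $(\varphi,f)$ differs from $(\pi,q)$ by at most $Ce^{-\alpha_*q}$, together with two spatial derivatives.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. Initial data.} Let $\eps>0$ be small and $\tau$ large. Since $\int^\infty dr/(1+r)=\infty$, for any $r_1$ there is a smooth function $\sigma(r)\le r$ such that
\[
\sigma=0\ \text{ on }[0,r_1],\qquad 0\le\sigma'\le1+\frac{c\eps}{1+r},\qquad \sigma(r)=r\ \text{ for large }r .
\]
Its higher derivatives can be bounded independently of $\eps$ and $r_1$. At time $-\tau$, let $\psi$ be $\pi_B$ followed by the radial map $r\mapsto\sigma(r)$, and send the rest of $M$ to the tip of $B$. We choose $c$ small and $r_1=r_1(\eps)$ large. As $w$ is increasing, \eqref{asym} gives
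\begin{equation}\label{lip}
P_B\le1+\eps\beta(u)
\end{equation}
at time $-\tau$. At the same time put $f=\tilde q$ and $y=\chi\big(q/(L_1+\langle\pi_E\rangle)\big)\pi_E$, where $\chi$ is a cutoff with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

These data are constant on $\{q\le L_1\}$, and their derivatives are bounded independently of $\eps$ and $\tau$. They agree with $(\pi,q)$ on $\{z\ge L_\eps\}$, for some $L_\eps$ independent of $\tau$.

The linear equations for $y$ and $f$ have solutions on $[-\tau,T)$ with $|dy|+|\nabla f|\le C$. By the standard theory (cf.\ \cite{CZ,LT}), the equation for $\psi$ has a short time solution with bounded derivatives, and it persists as long as $|d\psi|$ stays bounded.

\emph{Step 2. The bound \eqref{lip} is preserved.} Put
\[
V=2\rho\,\eps\beta\,(1+\eps\beta)\,\mathbf 1_{\{\eta\le2\}} .
\]
Suppose that at some point $P_B\le1+\mu$, where $\mu=\eps\beta(u)+\zeta$ and $\zeta\ge0$. We claim that for small $\eps$,
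\begin{equation}\label{two}
S\ge-\rho\,\eps\beta\,\mathbf 1_{\{\eta\le2\}}-\zeta,\qquad \Box(\eps\beta(u))\ge V-C\zeta .
\end{equation}
Indeed $0\le D_B+\mu\le1+\mu$, and all sectional curvatures of $B$ are at least $K_1$. So $S\ge K_1(\eta-1)_+-\mu\rho$ on $TB$. By \eqref{decay}, $K_1\ge\rho\eps\beta$ for small $\eps$. This gives the first inequality.

For the second one we use
\[
\Box\beta(u)=|\beta'|(1-\tr S)-\beta''|\nabla u|^2,\qquad |\nabla u|^2\le(1+\mu)(1-\bar R).
\]
We may assume $\eps\beta\le1$. If $\eta>2$, the claim follows from $\tr S=\langle D,\bRic\rangle\le\bar R$ and $2\beta''\le|\beta'|$. If $\eta\le2$, then by \eqref{pinch}
\[
\tr S\le\rho(\eta+(m+1)\mu)-\mu\bar R\le\rho(2+\mu)\le3\rho+\zeta .
\]
Now the claim follows from \eqref{beta-ineq}, because $\eps\beta(\beta''+2\rho\beta)\le C\eps(1+u)^{-3}$.

Let $\lambda$ be the largest eigenvalue of $P_B$, with unit eigenvector $v$. By \eqref{evol}, $\Box\lambda\le-2\lambda\langle Sv,v\rangle$. So by \eqref{two}, the function $\zeta=\lambda-1-\eps\beta(u)$ satisfies $\Box\zeta\le C(1+\zeta)\zeta$ wherever it is positive. The maximum principle gives $\zeta\le0$. Hence the solution exists on $[-\tau,T)$ and satisfies \eqref{lip}, and \eqref{two} holds with $\zeta=0$.

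\emph{Step 3. The Harnack inequality.} At time $-\tau$ we have $\mathcal H(a,p)=a^2(R+1)+|p|^2$ on $\{q\le L_1\}$. Elsewhere $\mathcal H$ is uniformly bounded. On $\{z\ge L_\eps\}$ it is $O(e^{-\alpha q})$, since it vanishes on the model. So $\nu\le C_*w_{L_\eps}$ at time $-\tau$, with $C_*$ independent of $\eps,\tau$.

By \eqref{nu} and \eqref{two}, $\Box(1+\nu)\le V(1+\nu)$. For small $\eps$, the function
\[
\bar v=1+C_*v_{L_\eps,\tau}+(C_*+2)\eps\beta(u)
\]
is at most $C_*+2$, so that $\Box\bar v\ge(C_*+2)V\ge V\bar v$. Therefore
\begin{equation}\label{nu-small}
\nu\le C_*v_{L_\eps,\tau}+C\eps .
\end{equation}

\emph{Step 4. Closeness to $\pi$.} Consider the maps $(\varphi,f)$ and $(\pi,q)$ into $N\times\R$, and let $d$ be the distance between their values. Both maps are uniformly Lipschitz. Both solve the harmonic map heat flow with drift $-(X,1)$, the second up to an error $O(e^{-\alpha q})$.

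Let $\Lambda$ be large. If $L_2=L_2(\Lambda)$ is large, then at points with $q\ge L_2$ and $d\le2\Lambda$ the squared distance is smooth, and the sectional curvature along the connecting geodesic is at most $1/(8\Lambda^2)$. The second variation formula bounds the Hessian of the squared distance, in both variables, from below by $-C\Lambda^{-2}d^2$. The drift does not increase $d$, since $\bar f$ is convex. Thus
\[
\Box d^2\le C\Lambda^{-2}d^2+C\Lambda e^{-\alpha q},
\]
with $C$ independent of $\Lambda$.

Let $\vartheta=\chi_3(d^2/\Lambda^2)$, where $\chi_3$ is smooth and concave, $\chi_3(x)=x$ for $x\le\frac12$, and $\chi_3=1$ for $x\ge2$. Then $\Box\vartheta\le C\Lambda^{-2}\vartheta+Ce^{-\alpha q}$ on all of $\{q\ge L_2\}$. Fix $\Lambda$ with $C\Lambda^{-2}\le\alpha/4$. We have $\vartheta\le1$, and $\vartheta=0$ on $\{z\ge L_\eps\}$ at time $-\tau$. By \eqref{exp} and the maximum principle,
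\begin{equation}\label{close}
\vartheta\le Ce^{-\alpha q}+e^{-\alpha(z-L_\eps)-\alpha(t+\tau)/4}\qquad\text{on }\{q\ge L_2\}.
\end{equation}

\emph{Step 5. The limit.} By \eqref{close}, the gradient bounds and interior estimates, we can take smooth subsequential limits, first as $\tau\to\infty$ and then as $\eps\to0$. By \eqref{nu-small} and Lemma \ref{scalar}(1), the limit satisfies (1). It also satisfies $\vartheta\le Ce^{-\alpha q}$. On $\{q\ge L_2\}$ its derivatives of all orders are uniformly bounded, by \eqref{asym} and interior estimates. So (2) follows by interpolation.
\end{proof}

From now on $(\varphi,f)$ is this solution. We increase $L_*$ so that $\eta<1$ on $\{q\ge L_*\}$. By interior estimates, $\nabla d\varphi$ is bounded on $M$ over each compact time interval.

\subsection{A volume estimate}

For $0<b\le1$ define functions on $N$ by
\[
\omega_0=-\sqrt{1+b^2|y|^2},\qquad \omega=b\bar f+\omega_0 .
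\]
We use the same letters for their pullbacks by $\varphi$.

\begin{lem}\label{volume}
We have $\int_{\{q\le L_*\}}e^\omega\,dv_{g(t)}\le C(b)$ for all $t\in I$.
\end{lem}

\begin{proof}
Let $q(x,t)\le L_*$ and $t'=t-\tau_0$. Let $\mathcal K$ be the heat kernel and $d\mathfrak m=\mathcal K(x,t;\cdot,t')dv_{g(t')}$, a probability measure. Every nonnegative supersolution $F$ satisfies $\int F\,d\mathfrak m\le F(x,t)$.

Applying this to $e^{-ct}\theta$, we can fix $\tau_0$, independent of $(x,t)$, such that $\mathfrak m\{q\le L_*\}\le\frac14$. Since $\Box\tilde q\ge-C$, we can then fix $L$ such that $\mathfrak m\{q\ge L\}\le\frac14$. So $\Omega=\{L_*<q(\cdot,t')<L\}$ has measure at least $\frac12$.

By \eqref{chain}, $\Box e^{-\omega}\ge-Ce^{-\omega}$. The Cauchy--Schwarz inequality gives
\[
\frac14\le\int e^{-\omega}d\mathfrak m\int_\Omega e^\omega d\mathfrak m\le Ce^{-\omega(x,t)}\int_\Omega \mathcal K(x,t;\cdot,t')\,e^\omega\,dv_{g(t')} .
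\]
Multiply by $e^{\omega(x,t)}$ and integrate in $x$. Since $R\ge0$, we have $\int\mathcal K(x,t;x',t')\,dv_{g(t)}(x)\le1$. So the integral in the lemma is at most $C\int_\Omega e^\omega dv_{g(t')}$. This is bounded by \eqref{asym} and Proposition \ref{map}(2).
\end{proof}

\section{Proofs of main results}

Orient $M$ so that $\pi$ preserves orientation. Let $J$ be the signed Jacobian of $\varphi$, and $J_B=\sqrt{\det P_B}$. Since $0\le P\le1$, Fischer's determinant inequality gives $|J|\le J_B$. Also $1-\eta\le J_B\le e^{-\eta/2}$ and $0\le\eta\le m+1$. Put
\[
\delta=\frac38,\qquad G=e^{-\delta\eta}-J,\qquad h=h(\eta)=\Big(1-\frac{\eta^2}{m^2}\Big)_+ .
\]
Then $G\ge e^{-\delta\eta}-e^{-\eta/2}\ge c\eta$. Moreover $G+\delta\eta\ge1-J\ge1-e^{-\tr D/2}$. Hence
\begin{equation}\label{G}
c\tr D\le G\le\eta+(J_B-J).
\end{equation}
We shall prove that for small $b$ the quantity
\[
\mathcal E(t)=\int_Me^\omega G\,dv_{g(t)}
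\]
satisfies
\begin{equation}\label{mono}
\mathcal E(t_2)\le e^{-b(t_2-t_1)/2}\,\mathcal E(t_1)\qquad(t_1<t_2<T).
\end{equation}

The Harnack inequality makes the volume of $M$ shrink fast enough where $\varphi$ is close to an isometry. Where $\varphi$ contracts strongly, it is better to use $R>0$. The cutoff $h$ passes from one bound to the other, and the factor $e^{-\delta\eta}$ supplies a gradient term which pays for the cutoff. This is the content of the next two lemmas. We set $h'=0$ for $\eta\ge m$, so that $h^2$ is $C^1$ with derivative $2hh'$.

\begin{lem}\label{kato}
We have $\big((2h'-\delta h)^2-\delta^2\big)|\nabla\eta|^2-2\delta|\nabla d\psi|^2\le-c|\nabla\eta|^2$.
\end{lem}

\begin{proof}
Let $v$ be a unit vector. As $\nabla d\psi$ is symmetric, $\nabla_v\eta=-2\langle\nabla d\psi,\operatorname{sym}(v\otimes d\psi)\rangle$. Here
\[
|\operatorname{sym}(v\otimes d\psi)|^2=\tfrac12(|d\psi|^2+|d\psi(v)|^2)\le\tfrac12(m+2-\eta).
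\]
So $|\nabla\eta|^2\le2(m+2-\eta)|\nabla d\psi|^2$, and it suffices to prove
\begin{equation}\label{cut}
(2h'-\delta h)^2-\delta^2\le\frac{0.96\,\delta}{m+2-\eta}.
\end{equation}
For $\eta<m$ we have $|2h'-\delta h|=\delta+x/m^2$, where $x=\eta(4-\frac38\eta)\le\frac{32}3$. The left side of \eqref{cut} is nonpositive if $\eta\ge m$ or $x\le0$. Otherwise it is at most $2.08\,\delta x/m^2$, since $m\ge20$. The cubic $\eta(4-\frac38\eta)(22-\eta)$ is less than $183$ on $[0,\frac{32}3]$. Therefore
\[
2.08\,x(m+2-\eta)\le2.08\big(183+\tfrac{32}3(m-20)\big)\le0.96\,m^2 .\qedhere
\]
\end{proof}

\begin{lem}\label{algebra}
The quantity
\[
h^2(\bar R-2\tr S)+2\delta\langle S,P\rangle-e^{\delta\eta}J_B\bar R
\]
is nonnegative. It is at least $c\bar R\eta$ where $\eta\le m/2$.
\end{lem}

\begin{proof}
Both assertions are linear in the curvature tensor of $B$. By \eqref{pinch}, this tensor is a nonnegative combination of two tensors. Each has constant curvature $1$ on a subspace $E$ and is extended by zero. In the first case $E=TB$, and in the second $E$ is the tangent space of the spherical orbit. We may treat them separately.

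Let $d=\dim E\in\{m,m+1\}$, let $D_E$ be the block of $D$ on $E$, and put $x=\tr D_E/d\in[0,1]$. Write $\eta=dx+x_0$, so that $x_0=0$ if $d=m+1$, and $x_0\in[0,1]$ if $d=m$. Then $\bar R=d(d-1)$, $\tr S=x\bar R$, and
\[
\langle S,P\rangle=\tr D_E\tr(1-D_E)-\tr(D_E-D_E^2)\ge x(1-x)\bar R .
\]
Moreover $J_B\le(1-x_0)^{1/2}(1-x)^{d/2}$. As $(1-x)^{1/2}e^{\delta x}\le1$ and $d\ge20$, we get $e^{\delta\eta}J_B\le(1-x)^{10}e^{15x/2}e^{-x_0/8}$. So it suffices to estimate $A_1-A_2$, where
\[
A_1=h^2(1-2x)+\tfrac34x(1-x),\qquad A_2=(1-x)^{10}e^{15x/2}e^{-x_0/8}.
\]

\emph{Case 1: $x\ge\frac12$.} Here $h\le1-x^2$, $(1-x)(2x-1)\le\frac18$ and $(1+x)^2\le\frac92x$. Hence
\[
A_1\ge\big(\tfrac34-\tfrac9{16}\big)x(1-x)\ge\tfrac3{32}(1-x).
\]
The function $(1-x)^9e^{15x/2}$ is decreasing, and its value at $\frac12$ is less than $0.084<\frac3{32}$. So $A_1\ge A_2$.

\emph{Case 2: $x\le\frac12$.} For both values of $d$ we have $\eta^2/m^2\le x^2+x/10+x_0/400$. Using $h^2\ge1-2\eta^2/m^2$, we find
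\[
A_1\ge1-x(1.45+2.35x-4x^2)-\frac{x_0}{200}\ge1-\frac95x-\frac{x_0}{200}.
\]
The function $-x^{-1}\log(1-\frac{11}6x)$ is convex, with values $\frac{11}6$ at $0$ and $2\log12<5$ at $\frac12$. So it is at most $\frac52+5x$, and
\[
(1-x)^{10}e^{15x/2}\le e^{-5x/2-5x^2}\le1-\tfrac{11}6x .
\]
As $e^{-x_0/8}\le1-x_0/10$, it follows that $A_2\le1-\frac{11}6x-x_0/120$. Thus $A_1-A_2\ge x/30+x_0/300\ge c\eta$. Finally, $\eta\le m/2$ implies $x\le\frac12$.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}

In the following pointwise computation all constants are independent of $b$. Put
\[
U=\omega-\delta\eta,\qquad U_1=f+\omega-u,\qquad p=\bar\nabla\omega-X .
\]
Since $Z=R-2\partial_tf-|\nabla f|^2-1$, the inequality $\mathcal H(1,p)\ge0$ reads
\[
R\ge2\partial_tU_1+|\nabla U_1|^2+1-|p|^2 .
\]
By \eqref{chain},
\begin{equation}\label{box-omega}
\Box\omega=-b-\bar\Delta\omega_0+\langle D,\bar\nabla^2\omega\rangle,\qquad \Box U_1=\Box\omega-\tr S .
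\end{equation}
Also $|p|^2=(1-b)^2(1-\bar R)+|\bar\nabla\omega_0|^2$. Hence
\begin{equation}\label{harnack}
R\ge2\Delta U_1+|\nabla U_1|^2+\mathcal V,\qquad
\mathcal V=\bar R-2\tr S+2\langle D,\bar\nabla^2\omega\rangle+\mathcal V_0,
\end{equation}
where
\[
\mathcal V_0=-b^2-(2b-b^2)\bar R-2\bar\Delta\omega_0-|\bar\nabla\omega_0|^2 .
\]

We have
\[
(\partial_t-R)e^U=\Delta e^U+e^U(\Box U-|\nabla U|^2-R).
\]
Split $R=h^2R+(1-h^2)R$ on the right and apply \eqref{harnack} to the first part. Completing the square gives
\[
-h^2e^U(2\Delta U_1+|\nabla U_1|^2)\le-\dv(2h^2e^U\nabla U_1)+e^U|h\nabla U+2h'\nabla\eta|^2 .
\]
Therefore
\begin{equation}\label{first}
\begin{split}
(\partial_t-R)e^U\le{}&\dv\big(e^U(\nabla U-2h^2\nabla U_1)\big)\\
&+e^U\big(\Box U+Q-h^2\mathcal V-(1-h^2)R\big),
\end{split}
\end{equation}
where $Q=|h\nabla U+2h'\nabla\eta|^2-|\nabla U|^2$.

For $Y\in\varphi^*TN$, define $Y^\#\in TM$ by $\iota_{Y^\#}dv_g=\varphi^*(\iota_Ydv_{\bar g})$. This does not require $d\varphi$ to be invertible. Cartan's formula gives
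\begin{equation}\label{second}
(\partial_t-R)(e^\omega J)=\dv\big(e^\omega(\partial_t\varphi)^\#\big).
\end{equation}
Since pullback commutes with the exterior derivative, we also have
\begin{equation}\label{third}
\dv(e^\omega p^\#)=J\dv_{\bar g}(e^\omega p)=-e^\omega J\,(b+\bar\Delta\omega_0+\bar R+\mathcal V_0).
\end{equation}
By \eqref{evol}, $\Box\eta=2|\nabla d\psi|^2+2\langle S,P\rangle$. Combining this with \eqref{box-omega}--\eqref{third}, we obtain
\begin{equation}\label{key}
(\partial_t-R)(e^\omega G)\le\dv\mathcal W+e^\omega(-bG-T_1+T_2+T_3),
\end{equation}
where
\begin{align*}
\mathcal W&=e^U(\nabla U-2h^2\nabla U_1)+e^\omega(p-\partial_t\varphi)^\#,\\
T_1&=e^{-\delta\eta}\big(h^2(\bar R-2\tr S)+2\delta\langle S,P\rangle+(1-h^2)R\big)-J\bar R,\\
T_2&=e^{-\delta\eta}\big(Q-2\delta|\nabla d\psi|^2\big),\\
T_3&=-G\,\bar\Delta\omega_0+(1-2h^2)e^{-\delta\eta}\langle D,\bar\nabla^2\omega\rangle-\mathcal V_0\,(h^2e^{-\delta\eta}-J).
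\end{align*}

We estimate these three terms. A point with $\eta>m/2$ lies in $\{q\le L_*\}$. At such a point $(1-h^2)R\ge c$ by Lemma \ref{scalar}(2), while $\bar R\le1$. So by Lemma \ref{algebra} and \eqref{G}, we have everywhere
\[
T_1\ge c\bar R\eta+(J_B-J)\bar R\ge c\bar RG .
\]
Next,
\begin{align*}
Q={}&\big((2h'-\delta h)^2-\delta^2\big)|\nabla\eta|^2\\
&+2\big(2hh'+\delta(1-h^2)\big)\langle\nabla\eta,\nabla\omega\rangle-(1-h^2)|\nabla\omega|^2 .
\end{align*}
Since $h(0)=1$, $h'(0)=0$ and $|\nabla\omega|\le2b$, the middle term is at most $Cb\eta|\nabla\eta|$. Lemma \ref{kato} and \eqref{G} give
\[
T_2\le Cb^2\eta^2\le Cb^2G .
\]
Finally, $|\bar\nabla^2\omega_0|\le Cb^2$, $|\bar\nabla^2\omega|+|\mathcal V_0|\le C(b^2+b\bar R)$, and $|D|+|h^2e^{-\delta\eta}-J|\le CG$. So
\[
T_3\le C(b^2+b\bar R)G .
\]
We now fix $b<\alpha_*/2$ so small that \eqref{key} becomes
\begin{equation}\label{pointwise}
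\partial_t(e^\omega G\,dv_g)\le\Big(\dv\mathcal W-\frac b2e^\omega G\Big)dv_g .
\end{equation}

It remains to integrate. On the model, where $\varphi$ is an isometry and $f=u$, we have $U=U_1=\omega$, $h=1$ and $p-\partial_t\varphi=\bar\nabla\omega$. So both $G$ and $\mathcal W$ vanish there. By \eqref{asym} and Proposition \ref{map}(2), after decreasing $\alpha_*$ beforehand so that $\alpha_*\le\alpha$,
\[
e^\omega G+|\mathcal W|\le Ce^{-\alpha_*q/2}\,e^{-b|\pi_E|}\qquad\text{on }\{q\ge L_*\}.
\]
The right side has bounded integral, uniformly in $t$. On $\{q\le L_*\}$ we have $G\le2$, and $e^{-\omega}|\mathcal W|$ is bounded over compact time intervals. By Lemma \ref{volume}, it follows that
\begin{equation}\label{bounded}
\sup_{t\in I}\mathcal E(t)<\infty,
\end{equation}
and that $\mathcal W$ is integrable over $M\times[t_1,t_2]$.

Multiply \eqref{pointwise} by time independent compactly supported cutoffs which increase to $1$ and whose gradients tend to zero uniformly on $M\times[t_1,t_2]$. Integrating and passing to the limit, we get \eqref{mono}.

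Let $t_1\to-\infty$ in \eqref{mono}. By \eqref{bounded}, $\mathcal E\equiv0$, so $D\equiv0$ by \eqref{G}. Thus each $\varphi(\cdot,t)$ is a local isometry from the complete connected manifold $(M,g(t))$ to the simply connected manifold $N$, hence an isometry. Now \eqref{flow} reduces to $\partial_t\varphi=-X\circ\varphi$. So $g(t)$ is the Ricci flow induced by the soliton $N$. \qed

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{steady}}

\begin{proof}[Proof of Theorem \ref{main}]
Put $m=n-k$ and $l=k-1$. Let $\Phi_t$ be the flow of $-X$, let $\bar g(t)=\Phi_t^*\bar g$, and let $r_t$ be the $\bar g(t)$-distance to $\{\text{tip}\}\times\R^l$.

We use the following theorem of Bamler--Lai \cite[Theorems 1.3 and 7.1]{BL}, which applies to every asymptotically $(n,k)$-cylindrical flow with dominant linear mode. After a parabolic rescaling of $g(t)$, there are $Y_0$ and a smooth family of diffeomorphisms onto their images $\iota_t:\{r_t>Y_0\}\to M$, $t<T$. They agree on their common domains, and for all $i\ge0$
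\[
|\nabla^i_{\bar g(t)}(\iota_t^*g(t)-\bar g(t))|_{\bar g(t)}\le C_ie^{-c_ir_t},
\]
with $C_i,c_i>0$ depending only on $i$ and $n$.

Since $\bar f\le r$, the maps $\Xi_t=\iota_t\circ\Phi_t^{-1}$ satisfy \eqref{asym} with $L_0=Y_0$. So Theorem \ref{rigid} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{steady}]
The induced flow is not a shrinking cylinder, because its time slices are mutually isometric. By \cite[Theorem 1.1]{BL}, either its linear or its quadratic mode is dominant. In the first case Theorem \ref{main} shows that $(M,g)$ is homothetic to $B^{n-k+1}\times\R^{k-1}$. If $k\ge2$, the Ricci tensor of this product has a kernel at every point, and its scalar curvature is a positive constant along $\{\text{tip}\}\times\R^{k-1}$. This gives the last assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACK} Angenent, S., Caputo, M. C. and Knopf, D., \textit{Minimally invasive surgery for Ricci flow singularities}, J. Reine Angew. Math., \textbf{672} (2012), 39--87.

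\bibitem{BL-MCF} Bamler, R. and Lai, Y., \textit{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem{BL} Bamler, R. and Lai, Y., \textit{Cylindrical Ricci flows and the PDE--ODI principle}, arXiv:2611.29246.

\bibitem{Bre} Brendle, S., \textit{Rotational symmetry of Ricci solitons in higher dimensions}, J. Differential Geom., \textbf{97} (2014), 191--214.

\bibitem{BN} Brendle, S. and Naff, K., \textit{Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions}, Geom. Topol., \textbf{27} (2023), 153--226.

\bibitem{Bry} Bryant, R., \textit{Ricci flow solitons in dimension three with $SO(3)$-symmetries}, preprint, 2005. For all dimensions see Chow, B. et al., \textit{The Ricci flow: techniques and applications, Part I}, Amer. Math. Soc., 2007, Chapter 1.

\bibitem{CL} Chan, P.-Y. and Lai, Y., \textit{Uniqueness of the Bryant soliton via the positive mass theorem}, arXiv:2611.31081.

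\bibitem{Chen} Chen, B.-L., \textit{Strong uniqueness of the Ricci flow}, J. Differential Geom., \textbf{82} (2009), 363--382.

\bibitem{CZ} Chen, B.-L. and Zhu, X.-P., \textit{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom., \textbf{74} (2006), 119--154.

\bibitem{CH} Chow, B. and Hamilton, R., \textit{Constrained and linear Harnack inequalities for parabolic equations}, Invent. Math., \textbf{129} (1997), 213--238.

\bibitem{DZ} Deng, Y. and Zhu, X. H., \textit{Higher dimensional steady Ricci solitons with linear curvature decay}, J. Eur. Math. Soc., \textbf{22} (2020), 4097--4120.

\bibitem{LT} Lee, M.-C. and Tam, L.-F., \textit{Rigidity of Lipschitz map using harmonic map heat flow}, arXiv:2207.11017.

\bibitem{Str} Streets, J., \textit{Scalar curvature, entropy, and generalized Ricci flow}, Int. Math. Res. Not., 2023.

\bibitem{ZZ} Zhao, Z. Y. and Zhu, X. H., \textit{Steady gradient Ricci solitons with nonnegative curvature operator away from a compact set}, arXiv:2402.00316.

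\end{thebibliography}
\end{document}
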